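# Blow-up of arbitrarily small smooth solutions of the defocusing Schrödinger equation on generic tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ge3$ be an integer and let $d$ be large. We prove that on a Baire generic flat $d$-torus the equation $iu_t=-\Delta u+|u|^{2p}u$ has solutions that blow up in finite time and whose initial data tend to $0$ in $C^\infty$. Their lifespan nearly matches the bound given by the local theory.

**Contents**

1. Introduction and statement of the theorems
2. The first step: a cascade
3. The second step: synthesis of a focusing wave
4. Proof of Theorem 2
5. Proof of Theorem 1

## 1. Introduction and statement of the theorems

We study, on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, the defocusing equation
$$i\partial_tu=\mathcal Q(D)u+\mathcal N(u),\qquad \mathcal N(u)=|u|^{2p}u\qquad(p\ge3,\ p\in\mathbb N).\tag{1.1}$$
Here $\mathcal Q$ is a positive definite quadratic form, so $-\mathcal Q(D)$ is the Laplacian of a flat torus. Diagonal forms give rectangular tori.

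A datum of size $\epsilon$ in $H^s$, $s>d/2$, gives a solution for a time $c\epsilon^{-2p}$. If $p(d-2)>2$, the conservation laws do not extend it, and on a torus it does not disperse. Whether all small smooth data give global solutions has therefore remained open; see [W2, sect. 1]. Wang constructed global quasi-periodic solutions in this regime [W1, W3], and proved almost global existence near many of them [W2]. We show that the general answer is negative.

**Theorem 1.** *Let $p\ge3$ and $\eta>0$. There is $d_*$ such that, for $d\ge d_*$, the following holds for all $\mathcal Q$ in a dense $G_\delta$ set of positive definite forms, and for all $\mathcal Q$ in a dense $G_\delta$ set of diagonal ones. For every $s$ and every $\epsilon_0>0$ there is $u_0\in C^\infty(\mathbb T^d)$ with $\|u_0\|_{H^s}<\epsilon_0$ whose solution has a finite lifespan $T^*$, and*
$$T^*\le\|u_0\|_{H^s}^{-2p-\eta},\qquad \limsup_{t\to T^*}\|u(t)\|_\infty=\infty .$$

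*Remark.* The dimension and the torus do not depend on $s$. Defocusing blow-up was discovered in [MRRS], and was extended to lower dimensions in [BCGS] and to tori in [CGSS, OA]. None of those data is small in $H^s$, $s>d/2$. For small data, Sobolev norms can grow [CKSTT] and even tend to infinity [C], in equations that are globally well posed. The blow-up in [O] uses the absence of gauge invariance. Our proof does not cover the square torus, almost every torus, $p\le2$, or low dimensions.

Theorem 1 rests on two further results, which involve the Euclidean equation
$$i\partial_tu=-\Delta u+\mathcal N(u),\qquad x\in\mathbb R^d.\tag{1.2}$$

**Theorem 2.** *For large $d$, (1.2) has a solution $\mathsf Q=(-t)^{-\kappa}F(x/\sqrt{-t})$, $t<0$, with $\operatorname{Re}\kappa=1/2p$, $F(0)\ne0$ and $|\partial^\alpha F|\le C_\alpha\langle x\rangle^{-1/p-|\alpha|}$.*

Let $\{\Box_j\}_{j\in\mathbb Z^d}$ be a smooth decomposition of frequency space into unit cubes. We use the modulation spaces (see [BO]) with norms
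$$\|f\|_{\mathcal X}=\sum\|\Box_jf\|_\infty,\qquad \|f\|_{\mathcal Z}=\sum\|\Box_jf\|_2 .$$
The algebra $\mathcal X$ contains the smooth periodic functions, and $\mathcal Z$ is an ideal in it. The group $e^{it\Delta}$ is isometric on $\mathcal Z$, and bounded on $\mathcal X$ for bounded $t$. By the Strichartz and Bernstein inequalities it maps $\mathcal Z$ into $L^{2p}_t\mathcal X$. This gives the usual *stability lemma*: an approximate solution bounded in $L^{2p}\mathcal X$, with Duhamel error small in $L^\infty\mathcal Z\cap L^{2p}\mathcal X$, is close to an exact one.

A solution $v\in L^{2p}((-\infty,t_1];\mathcal X)$ of (1.2) is *incoming* if $e^{-it\Delta}v\to g$ in $\mathcal Z$ as $t\to-\infty$, with $\hat g\in C_c^\infty$. In an *incoming family*, $g$ stays in a finite dimensional space and depends continuously on a compact parameter $\theta$. We write $\operatorname{Per}$ for the sum over a period lattice.

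**Theorem 3.** *Let $d\ge d(p,\eta)$ and let $v_\theta$ be an incoming family on $(-\infty,t_1]$, $t_1<0$. For $N=2^j\to\infty$ there are forms $\mathcal Q_N$ in a compact set, numbers $\epsilon\to0$ and $T\le\epsilon^{-2p-\eta/2}$, and smooth solutions $u_\theta$ of (1.1), continuous in $\theta$, with the following properties, uniformly in $\theta$. For every $s$, $\|u_\theta(0)\|_{H^s}=O(\epsilon)$. In Euclidean coordinates on the torus,*
$$\big\|N^{-1/p}u_\theta(T+t_1/N^2,x/N)-\operatorname{Per}v_\theta(t_1)\big\|_{\mathcal X}\to0 .$$

*A sketch of proof of Theorem 1.*

The conditions of [W1] keep resonant interactions confined. In sect. 2 we design a geometry in which they continue indefinitely. A fixed set of low modes produces four *pump* modes at a high frequency $K$, with amplitudes only polynomially small in $K$. Resonant right triangles also drive the cascades of [CKSTT, CF, C]. Our model system is a dyadic model of the type in [KP].

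The pumps amplify exponentially small perturbations. In sect. 3 we choose two such perturbations at random, but correlated, as in a hologram. Each stays small, and their product generates a prescribed wave that focuses once. Focusing gains $N^{d/2}$, while all losses are powers of $N$ independent of $d$. Errors are absorbed by exponential growth, as in [G]. This proves Theorem 3.

Sect. 4 constructs $\mathsf Q$ from an inner equation at a complex turning point, in the spirit of [KS]. In sect. 5 we show that $\mathsf Q$ is stable up to finitely many directions, following the general scheme of [MRRS]. We then show that an incoming family reaches it.

## 2. The first step: a cascade

Put $K=N^{40}$. In sects. 2 and 3 the exponent in $K^C$ depends only on $p$. We first choose $\delta=K^{-C}$ small. We then choose $\mu=\epsilon^{2p}=K^{-D_0}$, with $D_0=D_0(p,\eta)$ so large that all quantities $K^C\mu^c$ below are small.

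*The resonance geometry.* Let $v_0,\dots,v_7$ be $(1,0),(1,1),(0,1),\dots,(1,-1)$, in cyclic order. Let $r$ run over $\mathbb Z/8\cup\{1',3',5',7'\}$. For $r=j'$ put $v_r=v_j$ and $r\pm1=j\pm1$.

Introduce a symbol $o$, *band* symbols $s_r$, and *auxiliary* symbols $A_{ri},B_{ri}$. Let $\mathbb G$ be the abelian group they generate, subject to $o=0$ and
$$s_{r-1}+s_{r+1}+\sum_{i=1}^{p-1}B_{ri}=s_r+\sum_{i=1}^pA_{ri}.\tag{2.1}$$
This group is free. Our modes are the points $k=(\sigma,v)$ of $\mathbb G\times\mathbb Z^2=\mathbb Z^{d_0}$. Let $\mathcal S$ consist of the $(\sigma,0)$ with $\sigma=o$ or $\sigma$ auxiliary. Let $\Lambda$ consist of $\mathcal S$ and the *line modes* $(s_r,xv_r)$, $x\in\mathbb Z$.

A set of symbols is *balanced* if it contains equally many symbols from the two sides of each relation. Its indicator then extends to an affine function $L:\mathbb G\to\mathbb Z$. Among the symbols,
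$$1_r=L_{\{A_{r1},B_{r1}\}}L_{\{A_{r1},B_{r2}\}}$$
is the indicator of $A_{r1}$. Let $\mathcal P$ be the following finite set of quadratic polynomials:

- (a) $q=\sum_LL(L-1)$, and $|v|^2$;
- (b) $L(\sigma)\,e\cdot v$, where either $L$ contains exactly one band symbol $s_r$ and $e=v_r^\perp$, or it contains none and $e\in\{v_0,v_2\}$;
- (c) $1_r-L_{\{s_r,B_{r1}\}}\,v_r\cdot v/2K$, for primed $r$.

A tuple of $p+1$ modes with sign $+$ and $p+1$ modes with sign $-$ is *resonant* if $\sum\pm k_i=0$ and $\sum\pm P(k_i)=0$ for all $P\in\mathcal P$. It is *neutral* if each symbol has total sign zero.

A *triad* is a tuple whose symbols form a relation (2.1), and whose line modes have $v$-components $xv_{r-1}$, $xv_{r+1}$ and their sum. Here $x\in\mathbb Z$ is arbitrary for unprimed $r$, and $x=K$ for primed $r$. Triads are resonant.

**Lemma 2.1.** *Consider a resonant tuple.*

*(i) If all entries but one lie in $\Lambda$, then all do.*

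*(ii) If all entries lie in $\Lambda$, the tuple is neutral or a triad.*

*(iii) Suppose two entries of the same sign lie outside $\mathcal S$. Suppose the others lie in $\Lambda$, with at most one of them outside $\mathcal S$. Then the tuple is a triad.*

*Proof.* Clearly $q\ge0$. We claim that $q$ vanishes only at symbols. Write a zero of $q$ as $\sum m(\sigma)\sigma$, with $\sum m=1$ and, using (2.1), $\min_im(B_{ri})=0$. Every balanced set has mass $0$ or $1$.

Pairs $\{A,B\}$ give $m(A_{ri})\ge0$. Sets with two $A$'s and two $B$'s give $\min_im(A_{ri})=0$. Each band symbol can thus be completed to a balanced set by symbols of mass zero, and $\{o\}$ is balanced. Hence $m\ge0$, which proves the claim.

In (i) and (iii), $q$ therefore shows that the unknown entries have symbols as first components. The polynomials (b) then put them in $\Lambda$, except perhaps in (iii) when their two symbols coincide. This proves (i).

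The signed count of symbols is an integer combination of the relations. Since $2(2p-1)>2p+2$, it is zero or a single relation. In the latter case conservation of $v$, together with (c), gives a triad. This proves (ii).

It remains to exclude a neutral tuple in (iii). If both unknown entries have band symbols, two more line modes are needed to cancel them. Otherwise they have the same non-band symbol, and no line mode occurs. Then $|v|^2$ puts them in $\mathcal S$, a contradiction. $\square$

The quadratic part of $q$ is positive definite, since $q$ has finitely many zeros. Let $Q^0$ be the quadratic part of $\sum t_PP$, with $t_P$ near $1$ in case (a) and small otherwise. Fix a large constant $\beta=\beta(p)$, and choose the vector $(t_P,\beta)$ Diophantine. Then, for boundedly many $|k_i|\le K^C$ and integers $|E|\le K$,
$$\sum\pm Q^0(k_i)+\beta E\quad\text{is zero or has modulus at least }K^{-C}.\tag{2.2}$$
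It is zero only if $E=0$. For a tuple with $\sum\pm k_i=0$, the sum $\sum\pm Q^0(k_i)$ vanishes exactly when the tuple is resonant.

*The dyadic model.* Let $2^G=K^2$ and $\rho=K^{-3}$. Consider
$$b_g'=b_{g-1}^2-2b_gb_{g+1}-2\rho\varpi b_g\mathbf 1_{g=G}\quad(g\ge0),\qquad \varpi'=\rho b_G^2,\tag{2.3}$$
with $b_{-1}=0$, $b_0(0)=1$, and all other initial values zero.

**Lemma 2.2.** *For $0\le s\le K^5$,*
$$0\le b_g\le\min\big(2^{-g/2},\,C/(1+s)\big).$$
*If $2^{g_0/2}=4K^5$, then $b_g\le K^{-5}4^{-2^{g-g_0}}$ for $g\ge g_0$. Finally $\varpi(K^5)\asymp K^{-4}$.*

*Proof.* Positivity is preserved. The quantities $e_g=\sum_{h\le g}2^{h-g}b_h^2$ satisfy
$$e_g'=-4b_g^2b_{g+1}-2^{G-g+2}\rho\varpi b_G^2\,\mathbf 1_{g\ge G}.\tag{2.4}$$
So $b_g\le2^{-g/2}$.

Assume for now that $\rho\varpi\le K^{-5}$. Let $\sup_ge_g\le M^2$ at time $s$, with $M\ge K^{-5}$. If $e_g(s+1/M)>3M^2/4$, then $b_g^2=e_g-e_{g-1}/2\ge M^2/4$ on $[s,s+1/M]$. There
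$$b_{g+1}'\ge M^2/4-4Mb_{g+1},$$
so $b_{g+1}\ge cM$ on the second half of the interval. By (2.4), $\sup_ge_g(s+1/M)\le(1-c)M^2$. Iteration gives $b_g\le C/(1+s)$. Hence $\varpi\le C\rho/K$, which closes the assumption.

Since $e_G$ drops from $K^{-2}$ to $O(K^{-10})$, (2.4) gives $\int b_G^2\,ds\ge c/K$. The remaining bound follows by iterating $\sup b_{g+1}\le K^5\sup b_g^2$. $\square$

Let $Z^0$ take the value $b_g$ at the four modes $(s_j,2^{\lfloor g/2\rfloor}v_j)$, $j\equiv g\bmod 2$. Let it take the value $\varpi$ at the four *pumps* $(s_{j'},Kv_j)$, which we call $P_1,\dots,P_4$ in cyclic order.

Put $Q=Q^0+\mu Q^1$, where $Q^1=\sum c_r1_r$. With $\tau=\mu t$, the resonant system on $\Lambda$ is
$$i\frac{da_k}{d\tau}=Q^1(k)a_k+\partial_{\bar a_k}\mathcal H,\qquad \mathcal H=\frac1{p+1}\sum_{\rm resonant}a_{k_1}\cdots a_{k_{p+1}}\bar a_{k_{p+2}}\cdots\bar a_{k_{2p+2}}.\tag{2.5}$$
Fix a small constant $\nu=\nu(p)$. Initially let $a_o=1$. Give the auxiliary modes modulus $\nu$, except that $B_{r1}$ has modulus $\nu\rho$ for primed $r$.

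**Lemma 2.3.** *There are bounded $c_r,\omega_k,\omega$, a constant $c_0>0$, and a solution of (2.5) for $0\le\delta\tau\le K^5$ such that*
$$a_k=a_k(0)e^{-i\omega_k\tau}(1+O(K^C\delta))\ \text{ on }\mathcal S,\qquad a=c_0\delta e^{-i\omega\tau}\big(Z^0(\delta\tau)+O(K^C\delta)\big)\ \text{ off }\mathcal S.$$
*The last error is measured in $\ell^1$ with weight $e^{|v|/K^5}$, and it vanishes at $\tau=0$. The exponents do not depend on $\delta$.*

*Proof.* Write $I_k=|a_k|^2$ on $\mathcal S$, and write $z$ for the line modes. By Lemma 2.1(ii),
$$\mathcal H=h(I)+\omega(I)\sum|z_k|^2+2c\sum_{\rm triads}\operatorname{Re}(g_rz'z''\bar z)+O(z^4),\qquad g_r=\prod a_{B_{ri}}\prod\bar a_{A_{ri}}.\tag{2.6}$$
Here $c>0$, and only the triads depend on the phases on $\mathcal S$. Put $\omega=\omega(I(0))$ and $\omega_k=Q^1(k)+\partial_{I_k}h(I(0))$.

Choose $c_r$ so that $g_re^{-i\omega\tau}$ is constant under the rotation with frequencies $\omega_k$. Choose $c_0$ and the initial phases so that $-icc_0g_r(0)$ equals $1$, or $\rho$ for primed $r$. Write $z=c_0\delta e^{-i\omega\tau}Z$ and $s=\delta\tau$.

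While $\|Z-Z^0\|\le1$, the actions move by $O(K^C\delta^2)$ and the phases deviate by $O(K^C\delta)$. So, up to $O(K^C\delta)$, $Z$ solves a quadratic system. Each triad contributes $Z'Z''$ to the $s$-derivative of its output $Z$, and $-\bar Z''Z$, $-\bar Z'Z$ to those of its inputs, with a factor $\rho$ if $r$ is primed. By (2.3), $Z^0$ solves this system.

Each mode belongs to at most five triads. By Lemma 2.2, the linearization at $Z^0$ therefore has norm at most $C/(1+s)$ in the weighted space. Gronwall's lemma loses $K^C$, and the bootstrap closes. $\square$

Put $T=K^5/\delta\mu$, $T_0=K^{-1/2}T$, and
$$U^a(t,y)=\epsilon\sum_{k\in\Lambda,\ |v|\le K^6}a_k(\mu t)e^{ik\cdot y-iQ^0(k)t}.$$
The truncation causes errors $O(e^{-K})$, which we ignore.

*The linearized equation.* We now add transverse frequencies, $\xi=(k,\xi^\perp)$. Let $\mathcal Q$ be any extension of $Q$ with
$$\mathcal Q(\xi)\ge\tfrac12Q(k)+\tfrac\beta4|\xi^\perp|^2.\tag{2.7}$$
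The linearization of (1.1) at a function $U(t,y)$ is
$$i\partial_tw=\mathcal Q(D)w+(p+1)|U|^{2p}w+pU^{p+1}\bar U^{p-1}\bar w.\tag{2.8}$$
It preserves each *sector*, that is, each set of frequencies with $\pm\xi^\perp$ fixed.

Take $U=U^a$ and pass to the interaction picture. Each monomial of the coefficients couples pairs of frequencies by a *term* $\mu c(t)e^{i\Delta t}$, with $c$ varying at rate $O(\mu)$. We call $\Delta$ the *divisor*. As in [PP], terms acting on $w$ are *black* and terms acting on $\bar w$ are *red*. Black terms conserve the $L^2$ norm.

Any set of terms with $|\Delta|\ge\mu^{1/2}$ can be *deleted*. Indeed, dividing them by their divisors defines a conjugation $1+O(\mu^{1/2})$ that removes them and leaves an operator of norm $O(\mu^{3/2})$. This is Schur's test, since $\sum|a_k|=O(1)$. Such remainders are negligible over the time $T=K^C/\mu$.

Let $\mu\mathsf a$ be the sum of the black monomials with momentum and $Q^0$-frequency zero. Let $\mu\mathsf b_j$ be the sum of the coefficients of the red monomials with momentum $P_j$ and frequency $Q^0(P_j)$. By Lemma 2.1(ii),
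$$\mathsf a=\mathsf a_0+O(K^C\delta^2),\qquad \mathsf b_j=c_\nu a_oa_{P_j}+O(K^C\delta^2),\qquad c_\nu=p(p+1)+O(\nu).$$
Since $\varpi(K^5)-\varpi(s)\le C\rho/s$, there are $\gamma>0$ and $\omega'$ such that
$$\int_{T_0}^T\big(\mu|\mathsf a-\mathsf a_0|+|\mu\mathsf b_j-\gamma e^{-i\mu\omega't}|\big)\,dt=o(1),\qquad \gamma T\asymp K.\tag{2.9}$$
Let $H^\sigma_R$ have the norm $\|\langle D_y/R\rangle^\sigma w\|_2$.

**Proposition 2.4.** *There are $R=K^C$ and a solution $U(t,y)$ of (1.1) on $[0,T]$, with $U(0)=U^a(0)$, such that for every integer $\sigma\ge0$*
$$\|U-U^a\|_{H_R^\sigma}\lesssim K^C\epsilon\mu .$$
*In each sector, the flow of (2.8) from $t'$ to $t$ is bounded on $H^\sigma_R$ by*
$$K^Ce^{2\gamma(t-t')}\quad(T_0\le t'\le t\le T),\qquad e^{C\sqrt K}\quad(0\le t,t'\le T_0).\tag{2.10}$$

*Proof.* We first work in $L^2$, with $U^a$ in place of $U$.

*The sector $\xi^\perp=0$.* By (2.2) we may delete all nonresonant terms that are red or touch $\mathcal S$. By Lemma 2.1(i), the remaining terms touching $\mathcal S$ are those of the linearization of (2.5). On $\mathcal S$ we use the variations $J,\vartheta$ of the actions and phases. Let $n$ be the norm of the rest of $w$.

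By Lemma 2.1(iii), the remaining red terms off $\mathcal S$ are triads or have size $O(K^C\delta^2)$. With (2.6) we obtain, in the time $\tau$,
$$\begin{aligned}
|\dot n|&\le C\delta(1+\delta\tau)^{-1}n+K^C(\delta^2n+\delta|J|+\delta^2|\vartheta|),\\
|\dot J|&\le K^C(\delta^2n+\delta^3|J|+\delta^3|\vartheta|),\\
|\dot\vartheta|&\le K^C(\delta n+|J|+\delta^3|\vartheta|),
\end{aligned}$$
with exponents independent of $\delta$. So $n+\delta^{-1/2}|J|+\delta^{3/4}|\vartheta|$ has logarithmic derivative at most $C\delta/(1+\delta\tau)+K^C\delta^{5/4}$. We now fix $\delta$ small. The flow is then bounded by $K^C$ on all of $[0,T]$.

*The other sectors.* By (2.7), red terms without a line mode can be deleted. The rest have norm $O(\mu\|z\|_{\ell^1})$, whose integral over $[0,T_0]$ is $O(\sqrt K)$.

On $[T_0,T]$, call a red term *main* if it consists of one pump and factors $a_o,\bar a_o$. The other red terms have total norm $O(\nu\gamma)$. A conjugated pump gives a large divisor. The main terms that cannot be deleted have modulus $\gamma(1+O(\nu))$. They join $\xi$ to $P_j-\xi$, by an *edge with label* $j$, where
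$$|\mathcal Q(\xi)-\mathcal Q(\xi,P_j)|\le\mu^{1/2}.\tag{2.11}$$

No vertex has both labels $j$ and $j+2$, because $P_j+P_{j+2}$ is bounded and $\beta$ is large. No path has consecutive labels $i,j,i$, because adding (2.11) at the two middle vertices would give $Q(P_j)=Q(P_j,P_i)+o(1)=O(K)$. So the labels along a path rotate.

On a path with nine edges, (2.11) would hold with one label at $\xi$, $\xi+h$ and $\xi+2h$, where $h=\pm(P_1-P_2+P_3-P_4)\ne0$. This is impossible, since the second difference is $2Q(h)$. The same argument excludes cycles. The graph therefore has norm at most $2\cos(\pi/10)$, and the growth rate is at most $2\gamma$ for small $\nu$.

*Conclusion.* Commutators with $(\partial_y/R)^\alpha$ have norm $O(\mu K^6/R)$. Gronwall's lemma extends the bounds to $H_R^\sigma$ for $R=K^C$.

By Lemma 2.1(i), the error of $U^a$ in (1.1) is nonresonant. Dividing it by its divisors gives a corrector of size $K^C\epsilon\mu$ and a new error $K^C\epsilon\mu^2$. The bound in the sector $\xi^\perp=0$ and a bootstrap now give $U$. Replacing $U^a$ by $U$ changes (2.8) by $O(K^C\mu^2)$, which is negligible. $\square$

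## 3. The second step: synthesis of a focusing wave

Throughout this section $T_0\le t\le T$, and we write $\mathsf e=e^{\gamma(t-T)}$.

The *type* $(\Omega,\ell)\in\mathbb R^{1+d_0}$ of a frequency $\xi$ with $\xi^\perp\ne0$ is defined by
$$\mathcal Q(\pm\xi+h)=\Omega\pm\ell\cdot h+Q(h),\qquad h\in\mathbb Z^{d_0}.$$
Let $\Phi$ be a combination of exponentials of one type. Then $w[\Phi]=\Phi w^+(t,y)+\bar\Phi w^-(t,y)$ solves (2.8) as soon as $w^\pm$ solve a system that depends only on the type. The *response* to a source is the solution of (2.8) with that source which vanishes at $T_0$.

**Lemma 3.1.** *There are a function $\chi$ with $\chi(T)=1$, $|\chi|\lesssim\mathsf e^2$, $|\dot\chi|\lesssim\mu$, and an exceptional set of types of measure at most $K^C\mu^{1/2}$, with the following property. Let $(\Omega,\ell)$ be non-exceptional and of size at most $N^3$. Then there are types $(\Omega_j,\ell_j)$, $j=1,2$, with*
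$$\ell_1-\ell_2=\ell,\qquad |\ell_2|\le N^4,\qquad |\Omega_j-K|\le N^4,$$
*such that all types within $\mu^2$ of these carry solutions $w_j^\pm=O(\mathsf e)$ with the following property.*

*Take the quadratic Taylor term of $\mathcal N$ at $U$, evaluated on $w_1[\Phi_1]+w_2[\Phi_2]$. Keep the part containing $\Phi_1\bar\Phi_2$ or its conjugate. Replace $\Phi_1\bar\Phi_2$ by $\Theta=\sum_{|E|\le K}\Theta_E$, where $\Theta_E$ has type $(\Omega+\beta E,\ell)$ and frequencies $O(N)$. The resulting source $F[\Theta]$ is $O(\mu\|\Theta\|_2)$, and its response is*
$$\chi(t)e^{-i\Omega t}\Theta_0+O(K^C\mu^{1/2}\mathsf e^2\|\Theta\|_2).$$
*All bounds hold in every $H_R^\sigma$.*

*Proof.* Take $\ell_1,\ell_2$, of size at most $K$, as parameters. Set
$$\Omega_j=\tfrac12\ell_j\cdot P_j+c_1\mu,\qquad \ell=\ell_1-\ell_2,\qquad \Omega=\Omega_1-\Omega_2+c_2\mu,$$
with bounded $c_1,c_2$ chosen below. Let $\xi_1,\xi_2,\xi$ have these types. The divisors we meet are affine in $(\ell_1,\ell_2)$. Up to sign, their linear parts are:

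- $\ell_j\cdot h$, for a black term of momentum $h$ in the sector of $\xi_j$;
- $\ell_j\cdot(P_j+h-h')$, for a red term joining $\xi_j+h$ to $-\xi_j+h'$;
- $\ell\cdot h$, for a term leading from $\xi$ to $\xi+h$, or a source at $\xi+h$;
- $\ell_1\cdot(P_1-h)-\ell_2\cdot(P_2-h)$, for a term leading from $\xi$ to $-\xi+h$, or a source there.

Red terms with $|h|>K^8$ have large divisors, so only $K^C$ divisors matter. Outside a set of measure $K^C\mu^{1/2}$, all the nonconstant ones exceed $2\mu^{1/2}$. For given $(\Omega,\ell)$, the admissible $\ell_2$ fill a piece of hyperplane of measure at least $K^{-C}$. Fubini's theorem gives the exceptional set. Constant divisors are governed by (2.2).

*The solutions $w_j$.* After deletions, the pair $\xi_j$, $P_j-\xi_j$ decouples. Its amplitudes satisfy
$$i\dot{\mathsf s}=\mu\mathsf a\,\mathsf s+\mu\mathsf b_je^{2ic_1\mu t}\,\bar{\mathsf r},\qquad i\dot{\mathsf r}=\mu\mathsf a\,\mathsf r+\mu\mathsf b_je^{2ic_1\mu t}\,\bar{\mathsf s}.$$
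Take $2c_1=\omega'-2\mathsf a_0$. By (2.9) there is a solution with $\mathsf s=\mathsf e\,e^{-i\mu\mathsf a_0t}(1+o(1))$ and $\mathsf r=O(\mathsf e)$.

Any other surviving main term would have $h+h'=P_i$ and $h'-h=P_j$ with $i\ne j$. This is impossible: some balanced set contains the symbol of $P_i$ and not that of $P_j$, so $P_i-P_j$ is not divisible by $2$. Hence (2.10) holds in this sector with $\gamma$ in place of $2\gamma$.

Undoing the conjugation gives an approximate solution with error $K^C\mu^{3/2}\mathsf e$. So there is an exact solution $w_j$ within $K^C\mu^{1/2}\mathsf e$ of the two-mode one.

*The response.* By (2.10) we may compute it with $U^a$ and the two-mode solutions. Sources with divisor at least $\mu^{1/2}$ are divided by their divisors, and contribute only to the error. The remaining sources lie at $\xi$ and have $E=0$.

Those involving $\mathsf r$ must contain a line mode, because $P_1$, $P_2$ and $P_1-P_2$ have nonzero $v$-components. They are therefore of lower order. Those without a line mode add up to $\mathsf s_1\bar{\mathsf s}_2a_o$ times a positive polynomial in the actions. After deletions, the amplitude at $\xi$ solves
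$$i\dot\chi=\mu\mathsf a\chi+c\,\epsilon^{2p-1}e^{i(c_2-\omega_o)\mu t}\,\mathsf e^2(1+o(1)),\qquad c>0 .$$
This equation does not depend on $(\ell_1,\ell_2)$. With $c_2=\omega_o-\mathsf a_0$ we get $|\chi(T)|\asymp\epsilon^{2p-1}/\gamma\ge1/\epsilon$. It remains to replace $w_1[\Phi]$ by $w_1[\Phi/\chi(T)]$. $\square$

*The torus.* Write
$$\xi=(\xi',\zeta),\qquad \xi'=(k,m,n)\in\mathbb Z^{d_0+d_1+d_2},\qquad \zeta\in\mathbb Z^{d_3},$$
with dual variables $(x',X)$. Put
$$\mathcal Q(\xi)=Q(k)+\sum\beta_im_i^2+m\cdot Mk+\lambda(n)\cdot(k,m)+\beta(|n|^2+|\zeta|^2).\tag{3.1}$$
Here $\beta_i\in[\beta,2\beta]$, and the matrix $M$ has entries in $[0,1/N]$.

The linear map $\lambda$ is a system of digits. The vector $n$ consists of one block $\mathbb Z^8$ and, for each component of $\lambda$ and each $0\le i\le J$, one block $\mathbb Z^2$. Such a block $(n',n'')$ contributes $N^{-10i}(n'+\sqrt2n'')$ to its component. We fix $J$ with $N^{3-10J}\le\mu^3$.

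These forms satisfy (2.7) and stay in a compact set. We choose $d_1$ large depending on $D_0$, which determines $d_2$. We choose $d_3$ last.

Let $g$ be the scattering state of $v_\theta$. By Poisson summation, the periodization of $N^{1/p}(e^{iN^2(t-T)\Delta}g)(N\,\cdot)$ is
$$v^0=N^{1/p-d}\sum_\xi \mathsf g(\xi/N)e^{i\xi\cdot x-i(t-T)\mathcal Q(\xi)},$$
with $\mathsf g$ linear in $g$ and bounded in $C_c^\infty$. Call a frequency $\xi=O(N)$ *good* if $m\ne0$ and its type is not exceptional. This depends only on $\xi'$ and $|\zeta|^2$.

**Lemma 3.2.** *One can choose $\beta_i$ and $M$ so that the following hold.*

*(i) At most $K^C\mu^{1/2}N^d$ of the frequencies $\xi=O(N)$ are not good.*

*(ii) $\|v^0(t)\|_\infty\le\mu$ for $0\le t\le T-N^{-3/2}$.*

*(iii) Let $\xi$ be good and $E_1,E_2=O(N^2)$. There is $\xi_2'$ such that $(\xi_2'+\xi',\zeta_1)$ and $(\xi_2',\zeta_2)$, for $|\zeta_j|^2=E_j$, have types within $\mu^2$ of those given by Lemma 3.1.*

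*Proof.* Choose $\beta_i$ and $M$ uniformly at random. For $m\ne0$ the type of $\xi$ has density at most $K^C$. Also $N^{-d_1}\le\mu$. Markov's inequality gives (i) with probability $1-o(1)$.

Let
$$S(t)=N^{-1}\sup_x\Big|\sum_{|j|\le CN}e^{ijx-itj^2}\Big|.$$
Expanding $\mathsf g$ in exponentials and summing over $m$ first gives $\|v^0(T-t)\|_\infty\lesssim N^{1/p}\prod_i S(\beta_it)$.

For $N^{-3/2}\le t\le N^{-1/2}$, van der Corput's test gives $S(\beta_it)\lesssim N^{-1/4}$. For larger $t$, Weyl differencing gives $\mathbb E\,S(\beta_it)^2\lesssim N^{-1/2}\log N$. So the product has second moment $O(N^{-d_1/3})$. A union bound over a $\mu^3$-net of times proves (ii) for large $d_1$.

For (iii), take $\xi_2'=(0,m_2,n_2)$, where $m_2$ is a coordinate vector not parallel to $m$, and $n_2\perp n$.

In the block $\mathbb Z^8$ there are four pairwise orthogonal vectors, orthogonal to $n$, with a common squared length $1\le b\lesssim N^2$. To find them, multiply that block of $n$ by four octonion units, or take coordinate vectors if it vanishes. We prescribe $|n_2|^2=b\lfloor K/\beta b\rfloor$.

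The two types then impose linear conditions on $\lambda(n_2)$. They fix its first $d_0$ components, and the products of its other part with $m_2$ and $m$. These conditions have a solution of size at most $N^6$.

In each block $\mathbb Z^2$ choose an integer vector $u\ne0$ orthogonal to $n$, with $|u|\lesssim N$. The vector $bu$ contributes to $\lambda$ an amount between $cN^{-1-10i}$ and $CN^{3-10i}$ in modulus. A greedy expansion in multiples of these vectors gives the required $\lambda$ up to $O(\mu^3)$. Its squared length is a multiple of $b$ and is at most $N^{37}$. The four squares theorem in the block $\mathbb Z^8$ completes $|n_2|^2$ to the prescribed value. $\square$

*Proof of Theorem 3.* Decompose $\xi^\perp$ smoothly into cubes $\Box$ of side $N$. With $\sigma=d_0+1$ and normalized measure, put
$$\|f\|=N^{d/2}\sum_\Box\|\Box f\|_{H^\sigma_R},\qquad |f|=\sum_\Box\max_{|\alpha|\le\sigma}\|(\partial_y/R)^\alpha\Box f\|_\infty .$$
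Then
$$|fg|\lesssim|f||g|,\quad \|fg\|\lesssim|f|\|g\|,\quad \|fg\|\lesssim K^C\|f\|\|g\|,\quad \|f\|\lesssim N^{d/2}|f|,$$
and (2.10) holds for $\|\cdot\|$. Exponents $C'$ below may depend on $D_0,d_1,d_2$, but not on $d_3$.

*The random waves.* By van der Corput's test, the functions
$$\Psi_{\xi'}(X)=N^{-d_3/2}\sum_\zeta\mathsf g(\xi/N)e^{i|\zeta|^2/N+i\zeta\cdot X}$$
are uniformly bounded. Let $\Pi_E$ be the projection onto $|\zeta|^2=E$.

For each $\iota=(\xi',E,E_1,E_2)$ with $(\xi',E)$ good, of type $(\Omega,\ell)$, take an independent white noise
$$\omega_\iota=N^{-d_3/2}\sum_{\zeta\in[1,N]^{d_3}}g_\zeta e^{i\zeta\cdot X},$$
with standard complex Gaussians $g_\zeta$. Put
$$\begin{aligned}
\Phi_1^\iota&=N^{1/p-4d/5+d_3/2}\,e^{iT\Omega-iE/N}\,e^{i(\xi_2'+\xi')\cdot x'}\,\Pi_{E_1}(\Psi_{\xi'}\omega_\iota),\\
\Phi_2^\iota&=N^{-d/5}\,e^{i\xi_2'\cdot x'}\,\Pi_{E_2}\omega_\iota,
\end{aligned}$$
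and $\Theta^\iota=\mathbb E\,\Phi_1^\iota\bar\Phi_2^\iota$. Let $w_j=\sum_\iota w_j[\Phi_j^\iota]$ and $F=\sum_\iota F[\Theta^\iota]$.

The function $\mathbb E\,\Pi_{E_1}(\Psi\omega)\overline{\Pi_{E_2}\omega}$ has Fourier coefficients $\hat\Psi(\zeta)\pi_{E_1E_2}(\zeta)$, where $\pi\ge0$ and $\sum_{E_1,E_2}\pi=1$. So the main terms of Lemma 3.1 add up to the good part of $\chi v^0$. The errors are orthogonal for different $\pm(m,n)$, and there are $K^C$ indices for each. With Lemma 3.2(i),
$$\|\text{response to }F-\chi v^0\|\le K^C\mu^{1/4}\mathsf e^2,\qquad \|F\|\le K^C\mu.\tag{3.2}$$

*The fluctuations.* Each of the fields $\Pi_{E_1}(\Psi\omega_\iota)$, $\Pi_{E_2}\omega_\iota$ has $O(N^{d_3})$ Fourier coefficients, with covariance operator $O(N^{-d_3})$. So each field has pointwise variance $O(1)$. The same holds for $\Pi_{E'}$ applied to a product of two fields or their conjugates.

Gaussian moment bounds and Bernstein's inequality now give a realization in which all these functions, minus their means, are bounded by $N$. We choose it for a basis of the space of $g$'s, so that everything is continuous in $\theta$. Apart from the products coming from $w_1w_1$, the only nonzero means are the $\Theta^\iota$, their conjugates, and constants.

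Take the quadratic term of $\mathcal N$ on $w_1+w_2$, and remove from it $F$ and the part quadratic in $w_1$. Let $w_3$ be the response to what remains. Since (2.8) does not change the $X$-profile of a function in the range of $\Pi_{E'}$, (2.10) gives
$$|w_1|\le K^{C'}N^{-3d/10}\mathsf e,\qquad |w_2|\le K^{C'}N^{-d/5}\mathsf e,\qquad |w_3|\le K^{C'}N^{-2d/5}\mathsf e^2 .$$
Thus $W=U+w_1+w_2+w_3$ satisfies
$$i\partial_tW=\mathcal Q(D)W+\mathcal N(W)-F-F',\qquad \|F'\|\le K^{C'}N^{d/2-3d/5}\mathsf e^2 .$$
Fix $d_3$ so large that $\|F'\|\le\mu^{10}\mathsf e^2$ and $|W-U|\le\mu^{10}$.

*The solution.* Let $u$ solve (1.1) with $u(T_0)=W(T_0)$. At that time $u-U=O(e^{-cK})$ in every $H^s$. By the second bound in (2.10), this persists back to $t=0$, with a smaller $c$. The datum $U(0)$ has a fixed Fourier support and size $O(\epsilon)$. Hence $\|u(0)\|_{H^s}=O(\epsilon)$ for all $s$. Also $T=K^C\epsilon^{-2p}\le\epsilon^{-2p-\eta/2}$.

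For $T_0\le t\le T-N^{-3/2}$, write $u=W+\chi v^0+r$. Here $|U|\lesssim\epsilon$, $\|v^0\|\lesssim N$, and $|v^0|\lesssim\mu$ by Lemma 3.2(ii).

Suppose that $\|r\|\le\mu^{1/5}\mathsf e^2$. Then $K^C\|r\|\le\epsilon$, because $\epsilon\ge\mu^{1/6}$. So $u-W$ solves (2.8) with source $F$, up to an error of norm $K^C\epsilon^{2p-1}\mu^{2/5}\mathsf e^2$. By (2.10) and (3.2),
$$\|r\|\le K^C(\mu^{1/4}+\mu^{2/5-1/6})\,\mathsf e^2,$$
which closes the bootstrap.

For the remaining time we rescale as in the theorem, so that $-N^{1/2}\le t\le t_1$. We use $\mathcal Z$ with $L^2$ norms taken over a period cell. Then $\|W\|_{\mathcal X}\le K^C\epsilon$ and $\|F+F'\|_{\mathcal Z}\le K^C\mu$.

The vector fields $\nabla$ and $x+2it\nabla$ give
$$\|x^\alpha\partial^{\alpha'}v_\theta\|_2\lesssim\langle t\rangle^{|\alpha|},\qquad \|v_\theta\|_{\mathcal X}\lesssim\langle t\rangle^{-d/2}.$$
So $\operatorname{Per}v_\theta$ is bounded in $L^{2p}\mathcal X$ and solves the equation up to $O(N^{-\infty})$. At $t=-N^{1/2}$ it differs from $u-W$ by $O(N^{-1})$ in $\mathcal Z$. Gronwall's lemma in $\mathcal Z$ keeps $u-W-\operatorname{Per}v_\theta=O(N^{-1})$ up to $t_1$. $\square$

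## 4. Proof of Theorem 2

The letters in this section are independent of those used before. Put $a=1/2p$.

**Lemma 4.1.** *For some $\lambda_*\in\mathbb C\setminus\{0\}$, the equation*
$$q''+sq'+aq=\lambda q^{p+1}\tag{4.1}$$
*with $\lambda=\lambda_*$ has a solution in a half plane $\operatorname{Re}s\ge s_0$ such that $s^aq\to1$ and $q'=O(1/s)$ as $|s|\to\infty$ there.*

*Proof.* We seek $q$ as the Laplace transform of $\phi(k)=k^{a-1}e^{k^2/2}\Phi(k)$. This gives the Volterra equation
$$\Phi'=-\lambda k^{-a}e^{-k^2/2}\phi^{*(p+1)},\qquad \Phi(0)=1/\Gamma(a).\tag{4.2}$$
Its solution $\Phi_\lambda$ is a power series in $-\lambda$ with nonnegative, nondecreasing coefficients.

If the Gaussian factors are dropped, the solution for the parameter $-\lambda<0$ corresponds to $q=(s^{1/2}-2p\lambda)^{-1/p}$. It is
$$\Phi^0(k)=\sum_m\frac{(1/p)_m\,(2p\lambda\sqrt k)^m}{m!\,\Gamma(a+m/2)},$$
and $\log\Phi^0\asymp\lambda^2k$ when $\lambda^2k$ is large. Induction on the coefficients gives
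$$e^{-k^2/2}\Phi^0\le\Phi_{-\lambda}\le\Phi^0.\tag{4.3}$$

In the convolution at a point $l$, single out the largest variable $k_0\ge l/(p+1)$. Then $l^2-\sum k_i^2\ge2k_0\sum_{i\ge1}k_i$. So if $|\Phi|\le\Phi^+$ with $\Phi^+$ nondecreasing,
$$l^{-a}e^{-l^2/2}|\phi^{*(p+1)}(l)|\le\frac Cl\,\Phi^+(l)\Big(\int_0^\infty k^{a-1}\Phi^+(k)e^{-lk/(p+1)}dk\Big)^p.\tag{4.4}$$
With (4.3), this gives $\Phi_{-\lambda}'\le C\lambda l^{-3/2}\Phi_{-\lambda}$ for $l\ge C\lambda^2$. Therefore $S(\lambda)=\Phi_\lambda(\infty)$ is entire, and $|S(\lambda)|\le Ce^{C|\lambda|^4}$. On the other hand, (4.3) at $k=c\lambda^2$ gives $S(-\lambda)\ge e^{c\lambda^4}$ for large $\lambda>0$.

Suppose that $S$ has no zero. By Hadamard's theorem $S=e^P$, where $P$ is a real quartic with positive leading coefficient. So $S$ is positive and unbounded on $\mathbb R_+$.

The set of $\lambda\ge0$ with $\Phi_\lambda\ge0$ is closed. On it $\Phi_\lambda$ decreases to $S(\lambda)>0$, so the set is also open. Hence $S\le1/\Gamma(a)$ on $\mathbb R_+$, a contradiction.

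Let $S(\lambda_*)=0$ and $B=\sup|\Phi_{\lambda_*}|$. Fix a large $s_0$. Keep $\Phi$ on $[0,s_0]$, and beyond $s_0$ integrate (4.2) from infinity. By the multilinear form of (4.4), this defines a contraction of $\{|\Phi|\le B\}$, with fixed point $\Phi_{\lambda_*}$.

This map preserves the bound $|\Phi|\le Be^{(s_0k-k^2)/2}$, because for $k\ge s_0$
$$\int_k^\infty l^{-1/2}e^{(s_0l-l^2)/2}dl\le Cs_0^{-3/2}e^{(s_0k-k^2)/2}.$$
So $|\phi|\le Bk^{a-1}e^{s_0k/2}$, and $q$ is defined for $\operatorname{Re}s\ge s_0$. Since $\Phi'=O(k^{-1/2})$ near $0$, the asymptotics follow by one integration by parts on $k\ge1/|s|$. $\square$

*Proof of Theorem 2.* Let $n=d/2$ and $\kappa=a+ib$. We seek $\mathsf Q=(-t)^{-\kappa}f(z)$, with $z=|x|^2/(-4nt)$. The equation is
$$\frac znf''+(1+iz)f'+i\kappa f=f^{p+1}\tilde f^p,\qquad \tilde f(z)=\overline{f(\bar z)}.$$
Write
$$f=A(1+iz)^{-\kappa}\exp\int_0^zy,\qquad y_0=-i\kappa/(1+iz).$$
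The equation becomes
$$\frac zny'+(1+iz)y=H,\qquad H=(f\tilde f)^p-\frac zn\big(y_0'+(y_0+y)^2\big).\tag{4.5}$$
For $\lambda$ near $\lambda_*$, choose $A>0$ and $b=O(1/\log n)$, continuously in $\lambda$, so that
$$i\lambda=A^{2p}n^{p\kappa/2}(2i)^{-1/2}.$$

Fix a large $M$, and then let $n$ be large. The constants $C$ below are independent of both. We work in the sector $|\arg z|\le\vartheta$, where $\cos\vartheta=M/\sqrt n$. We use holomorphic $H$, continuous up to the two boundary rays, with norm
$$\|H\|=\sup|H/\varrho|,\qquad \varrho=n^{-1/4}(1+z^2)^{-1/2}.$$

Put $H_0=\varrho\,(ze^{-i\vartheta})^{-iM\sqrt n}$, which has norm $1$. Define $\sigma=\sigma(H)$ by
$$\int_0^{\infty e^{i\vartheta}}z^{n-1}e^{inz}(H-\sigma H_0)\,dz=0.\tag{4.6}$$
On the upper ray $z=re^{i\vartheta}$ we have $|z^ne^{inz}|=e^{n(\log r-r/r_*)}$, with $r_*=1/\sin\vartheta$. This weight concentrates within $n^{-1/2}$ of $r_*$, where $H_0$ cancels the oscillation of $e^{inz}$. So $|\sigma|\le C\|H\|$. Let
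$$y(z)=nz^{-n}e^{-inz}\int_0^zw^{n-1}e^{inw}(H-\sigma H_0)\,dw.$$
By (4.6) we may also integrate from $\infty e^{i\vartheta}$. In particular $y$ is bounded in the sector.

On the upper ray, integrate from $0$ if $r\le r_*$ and from infinity otherwise. On the lower ray, integrate from $0$. In each case the weight increases towards $z$, and $|\varrho|$ changes by at most a factor $C(1+\sqrt n|w-z|)$. Laplace's method gives
$$|y|\le\frac{C\|H\||\varrho|}{|r-r_*|+n^{-1/2}}\ \text{ on the upper ray},\qquad |y|\le\frac{C\|H\||\varrho|}{1+r}\ \text{ on the lower ray}.\tag{4.7}$$

Thus $\int|y|$ is at most $C\|H\|M^{-1/2}\log M$ on the upper ray, and $o(\|H\|)$ on the lower one. The Phragmén–Lindelöf principle extends the bound on $\int_0^zy$ to the sector. On the rays we also have
$$\frac{|z|}n\big(|y_0'|+|y_0+y|^2\big)\le CM^{-1/2}(1+\|H\|)^2|\varrho|.$$
Hence, for large $M$, the second formula in (4.5) defines a contraction of a ball of radius $C(1+|\lambda_*|)$. Let $\sigma_n(\lambda)$ be the value of $\sigma$ at its fixed point. It is continuous in $\lambda$, and we need it to vanish.

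Put $z=i+s/\sqrt n$ and $y=\sqrt n\,Y$, and let $n\to\infty$. The upper ray becomes the line $\operatorname{Re}s=M$, and the lower ray drops out. By (4.7) and dominated convergence, each Picard iterate converges to the corresponding iterate of
$$i(Y'+sY)=H-\sigma H_0,\qquad H=i\lambda q^p-i\Big(\frac a{s^2}+\frac{q'^2}{q^2}\Big),\qquad q=s^{-a}\exp\int_{M-i\infty}^sY .$$
Here $H_0=(2is)^{-1/2}e^{-M(s-M)}$, and $\sigma$ is the number for which $Y$ is bounded on the line.

By the same estimates this limit problem is a contraction for $|\lambda|<|\lambda_*|+1$, and it is holomorphic in $\lambda$. So $\sigma_n\to\sigma_\infty$ uniformly near $\lambda_*$, with $\sigma_\infty$ holomorphic in that disc.

When $\sigma=0$ the limit problem is (4.1). For large $M$ the solution of Lemma 4.1 lies in the ball, so $\sigma_\infty(\lambda_*)=0$.

If $\sigma_\infty(0)=0$, then $q$ is a bounded solution of $q''+sq'+aq=0$ on the line. This operator is symmetric for the weight $e^{s^2/2}$ and maps the polynomials onto themselves. All moments of $e^{s^2/2}q$ then vanish, which is absurd.

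So $\lambda_*$ is an isolated zero of $\sigma_\infty$. A winding number argument gives a zero of $\sigma_n$ for every large $n$.

For that $\lambda$, $f$ solves the equation and is $O(\langle z\rangle^{-a})$ in the sector. Cauchy's estimates give the bounds at infinity. Since $f$ and $f'$ are bounded near $0$, elliptic regularity gives smoothness at $x=0$. Finally $F(0)=A\ne0$. $\square$

## 5. Proof of Theorem 1

**Proposition 5.1.** *There is a continuous family $\phi_\theta\in C_c^\infty(\mathbb R^d)$, with $\theta$ in a finite dimensional ball, with the following property. Let $\psi_\theta$ solve (1.2) with $\psi_\theta(-1)=\phi_\theta$. For every $C_0$ there are $t_1\in(-1,0)$ and a compact set $\Theta$ of parameters for which $\psi_\theta$ exists up to $t_1$, such that the following holds.*

*Let $\Gamma$ be a lattice with sufficiently large minimal distance. Let $u_\theta$, $\theta\in\Theta$, be a continuous family of smooth $\Gamma$-periodic data at time $t_1$ with*
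$$\|u_\theta-\operatorname{Per}\psi_\theta(t_1)\|_{\mathcal X}\le C_0 .$$
*Then one of the corresponding solutions blows up in $L^\infty$ at time $0$.*

*Proof.* Norms are those of $\mathcal X$. For $\varrho\ge1$ let $\mathcal R_\varrho f=\varrho^{-2\kappa}f(\cdot/\varrho)$. It maps $\mathsf Q(-\varrho^{-2})$ to $\mathsf Q(-1)$, and $\|\mathcal R_\varrho\|\le C\varrho^{-1/p}$.

Let $\mathcal S_\varrho$ be the flow linearized at $\mathsf Q$, from $-1$ to $-\varrho^{-2}$, followed by $\mathcal R_\varrho$. These operators form a semigroup. Write $\mathcal S_\varrho=\mathcal F_\varrho+\mathcal K_\varrho$, where $\mathcal F_\varrho$ comes from the free flow. Then $\|\mathcal F_\varrho\|\le C\varrho^{-1/p}$.

Let $\Gamma$ have minimal distance $L$. Cut $\mathsf Q$ off at scale $L/2$ and periodize it. The result $\mathsf Q_\Gamma$ solves the equation up to $O(L^{-1/p})$. Define $\mathcal S^\Gamma_\varrho=\mathcal F_\varrho+\mathcal K^\Gamma_\varrho$ on periodic functions by linearizing at $\mathsf Q_\Gamma$.

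*Compactness.* Fix $\varrho$. Up to an arbitrarily small error, the potentials are supported within a fixed distance of $\Gamma$; in the Euclidean case read $\Gamma=\{0\}$. Let $\mathcal T_\Gamma$ be multiplication by the potentials followed by the Duhamel integral. For every $M$,
$$|\Box_j\mathcal T_\Gamma h(t,x)|\lesssim\sum_{l,\pm}\langle j\pm l\rangle^{-M}\sup_s\|\Box_lh(s)\|_\infty\int_{-1}^t\big\langle\operatorname{dist}(x-2j(t-s),\Gamma)\big\rangle^{-M}ds.$$
The integral is $O(|j|^{-1}+L^{-1})$. For bounded $j$ it is small far from $\Gamma$.

Let $\mathcal T'$ be $\mathcal T_{\{0\}}$ followed by a large frequency cutoff and a large spatial cutoff. It follows that $\mathcal T'$ approximates $\mathcal T_{\{0\}}$, and that $\operatorname{Per}\mathcal T'$ approximates $\mathcal T_\Gamma$ for large $L$. By the supports, $(\operatorname{Per}\mathcal T')^m=\operatorname{Per}\mathcal T'^m$. The Duhamel series converge uniformly in the norm $\sum_l\sup_se^{-Cs}\|\Box_lh(s)\|_\infty$, for large $C$.

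So $\mathcal K_\varrho$ and $\mathcal K_\varrho^\Gamma$ are approximated in norm by $\mathcal K'$ and $\operatorname{Per}\mathcal K'$, where $\mathcal K'$ maps bounded sets into bounded sets of $C_c^\infty$. In particular $\mathcal K_\varrho$ is compact. It is also *local*: it tends to zero on bounded sequences that tend to zero locally uniformly.

*The splitting.* The essential spectral radius of $\mathcal S_2$ is at most $2^{-1/p}$. So its spectral projection $\Pi$ for $|z|\ge1$ has finite rank. For some $0<\alpha<1/2p$ and all dyadic $\varrho$,
$$\|\mathcal S_\varrho(1-\Pi)\|\le C\varrho^{-2\alpha},\qquad \|\mathcal S_\varrho^{-1}\Pi\|\le C\varrho^{\alpha/2}.$$
Since $\Pi=\lim\mathcal S_\varrho^{-1}\Pi\mathcal K_\varrho=\lim\mathcal K_\varrho\mathcal S_\varrho^{-1}\Pi$, the operator $\Pi$ is local and its range lies in the closure of $C_c^\infty$.

For Schwartz $f$ we have $\|\operatorname{Per}f\|\to\|f\|$ and $\Pi\operatorname{Per}f\to\Pi f$ as $L\to\infty$. Fix $\varrho$ large and put $\vartheta=\varrho^{-\alpha}$. Then, for large $L$ and in the Euclidean case,
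$$\|\mathcal S_\varrho^\Gamma h\|\le\tfrac\vartheta4\|h\|+C_1\|\Pi h\|,\qquad \|\Pi\mathcal S_\varrho^\Gamma h-\mathcal S_\varrho\Pi h\|\le o(1)\|h\|.\tag{5.1}$$
Moreover $G=\vartheta^{-1}\mathcal S_\varrho$ has $\|G^{-1}\|\le1/4$ on the range of $\Pi$.

*Shooting.* We may assume $C_1\ge1$. Let $c=\vartheta/4C_1$ and let $\delta$ be small. For $\theta$ in the unit ball of the range of $\Pi$, choose $\phi_\theta\in C_c^\infty$, affine in $\theta$, so that $h_0=\phi_\theta-\mathsf Q(-1)$ has $\|h_0\|\le\delta$ and $\Pi h_0=c\delta\theta$.

Given $C_0$, choose $n$ with $C_0\varrho^{-n/p}\ll c\delta\vartheta^n$, and put $t_1=-\varrho^{-2n}$. Define
$$h_j=\mathcal R_{\varrho^j}(\psi_\theta-\mathsf Q)(-\varrho^{-2j})\ \ (j<n),\qquad h_j=\mathcal R_{\varrho^j}(u_\theta-\mathsf Q_\Gamma)(-\varrho^{-2j})\ \ (j\ge n).$$
Let $x_j=\Pi h_j/(c\delta\vartheta^j)$. Let $\Theta_j$ be the compact set where $\|x_0\|,\dots,\|x_j\|\le1$, and put $\Theta=\Theta_{n-1}$.

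Each step is the linear map plus $O(\|h_j\|^2+(\varrho^jL)^{-1/p})$. At step $n$ there is a further change of $\|h_n\|$ and $\Pi h_n$, of size $O(C_0\varrho^{-n/p})+o(1)$. By (5.1) and induction, $h_{j+1}$ is defined and continuous on $\Theta_j$, and there
$$\|h_{j+1}\|\le\delta\vartheta^{j+1},\qquad e_j:=x_{j+1}-Gx_j\ \text{ has }\ \|e_j\|\le1 .$$

Extend each $e_j$ continuously to the whole ball, with the same bound. Brouwer's theorem gives $\theta=-\sum_jG^{-j-1}e_j(\theta)$. For this $\theta$, induction shows that $x_j=-\sum_iG^{-i-1}e_{i+j}(\theta)$ has norm at most $1/3$ for all $j$. So $h_j\to0$, and $|u_\theta(-\varrho^{-2j},0)|\to\infty$. $\square$

The solutions $\psi_\theta$ need not scatter in the past. We repair this by adding fast beams that act as a lens.

**Proposition 5.2.** *There is $C_0$, independent of $t_1$ and $\Theta$, for which there is an incoming family with*
$$\|v_\theta(t_1)-\psi_\theta(t_1)\|_{\mathcal X}\le C_0-1\qquad(\theta\in\Theta).$$

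*Proof.* Shift time so that the data $\phi_\theta$ are given at $t=0$.

For large $b$, data near $e^{-ib|x|^2/4}\phi_\theta$ in the Schwartz space give solutions on $(-\infty,0]$ with
$$|\partial^\alpha\psi|\lesssim\langle t\rangle^{-d/2}\big\langle x/\langle t\rangle\big\rangle^{-M}.\tag{5.2}$$
Indeed, the pseudoconformal transformation reduces this to local existence for a time $1/b$ [CW]. Fix such a $b$.

Choose a small radial $f\in C_c^\infty(\mathbb R^{d-1})$ such that, on the supports of the $\phi_\theta$,
$$\Big(\int_{S^{d-1}}|f|^2(x-(x\cdot\omega)\omega)\,d\omega\Big)^p=c-c'|x|^2,\qquad c'>0.\tag{5.3}$$
Near $0$ this is solved by a power series for $|f|^2$, since the average multiplies $|x|^{2m}$ by a number of size at least $c(1+m)^{-1/2}$. One then dilates and cuts off.

Let $\chi\in C_c^\infty(0,1)$ be real and nonzero, and let $V\varepsilon\ge1$. Let $B$ solve (1.2) with datum $\chi(x_1/2V\varepsilon)f(x_\perp)$. Energy estimates with the vector fields $\nabla_\perp$, $x_\perp+2it\nabla_\perp$ and $V\varepsilon\partial_1$ show that $B$ is global and that, uniformly in $V$ and $\varepsilon$,
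$$|\partial^\alpha B|\lesssim\langle t\rangle^{-(d-1)/2}\big\langle x_\perp/\langle t\rangle\big\rangle^{-M}.\tag{5.4}$$

Take unit vectors $\omega_1,\dots,\omega_J$ that satisfy no integer relation and become equidistributed as $J\to\infty$. Rotating and boosting $B$ gives exact solutions
$$B_j=e^{iV\omega_j\cdot x-iV^2t}\,B(t,\omega_j\cdot x-2Vt,x_\perp),$$
where $x_\perp$ is now the component orthogonal to $\omega_j$.

As $V\to\infty$, the amplitude of $B_j$ converges locally to a function $b_j(t,x)$. This is the value at time $t$ of the $(d-1)$-dimensional solution with datum $\chi(-t/\varepsilon)f$. It vanishes unless $-\varepsilon<t<0$. Let $\psi$ solve the averaged equation
$$i\partial_t\psi=-\Delta\psi+\int_{\mathbb T^J}\mathcal N\Big(\psi+\sum e^{i\varphi_j}b_j\Big)d\varphi,\qquad \psi(0)=\phi_\theta .\tag{5.5}$$
For $t\ge0$ it equals $\psi_\theta$.

The nonlinearity in (5.5) is $(p+1)!\,(\sum|b_j|^2)^p\psi+O(J^{p-1})$. Take $\varepsilon=c''J^{-p}$. By (5.3), for a suitable $c''$, $\psi(-\varepsilon)$ tends to a constant phase times $e^{-ib|x|^2/4}\phi_\theta$ as $J\to\infty$. Fix $J$ so large that (5.2) holds. By (5.4), $\sum\|B_j(t)\|_{\mathcal X}$ is bounded by a constant $C_0-2$, independent of $V$ and $t$.

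The error of $\psi+\sum B_j$ in (1.2) is a finite sum of terms
$$c_m^V(t,x)\prod_je^{im_j(V\omega_j\cdot x-V^2t)},\qquad m\in\mathbb Z^J.$$
Each monomial in $c_m^V$ contains $\psi$ or two different beams. By (5.2), (5.4) and dominated convergence, $c_m^V\to c_m$ in $L^1_t\mathcal Z$. Each $c_m$ is Schwartz in $x$ and supported in $-\varepsilon\le t\le0$, and $c_0=0$ by (5.5).

For $m\ne0$ the spatial frequency is of order $V$. Waves emitted at different times then separate, so the Duhamel integral tends to $0$ in $L^\infty\mathcal Z$.

For large $V$ the stability lemma gives exact solutions on $(-\infty,t_1]$ close to $\psi+\sum B_j$. They depend continuously on $\theta$ and scatter in $\mathcal Z$. We approximate their scattering states by a partition of unity in $\theta$, and apply the lemma once more. This gives the incoming family. $\square$

*Proof of Theorem 1.* Take $d$ large enough for Theorems 2 and 3. Take $C_0$ from Proposition 5.2, and then $t_1,\Theta$ from Proposition 5.1. Apply Theorem 3 to the resulting incoming family.

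For large $N$, the rescaled solutions satisfy the hypothesis of Proposition 5.1 with strict inequality. By continuous dependence this remains true, with the same initial data, for all forms in a neighborhood $\mathcal U_N$ of $\mathcal Q_N$. So each form in $\mathcal U_N$ has a solution that blows up at a time at most $\epsilon^{-2p-\eta/2}$, with datum $O(\epsilon)$ in every $H^s$. Pass to a subsequence with $\mathcal Q_N\to\mathcal Q_\infty$.

Let $M$ be an injective integer matrix and $\lambda>0$, and suppose that $\tilde{\mathcal Q}(M\xi)=\lambda^2\mathcal Q(\xi)$. If $u$ solves (1.1) for $\mathcal Q$, then
$$\lambda^{1/p}u(\lambda^2t,M^Tx)\tag{5.6}$$
solves it for $\tilde{\mathcal Q}$.

The square matrices $M/\lambda$ are dense in $GL_d(\mathbb R)$. Given an open set $\mathcal O$ of forms, we can therefore fix $M,\lambda$ that send $\mathcal Q_\infty$ into $\mathcal O$. Now let $N\to\infty$. For each integer $s$, some open subset of $\mathcal O$ consists of forms having a blow-up solution with
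$$\|u_0\|_{H^s}<1/s,\qquad T^*\le\|u_0\|_{H^s}^{-2p-\eta}.$$
Such forms thus contain an open dense set. The intersection over $s$ is the required dense $G_\delta$.

For diagonal forms, fix one admissible $d$. Write $\mathcal Q_\infty=\sum_{i\le r}c_i(l_i\cdot\xi)^2$ with $c_i>0$ and integer vectors $l_i$ whose squares span all quadratic forms. Every nearby form has the same representation, with nearby $c_i$.

Take $M\xi=(n_i\,l_i\cdot\xi)_{i\le r}$ with $n_i\in\mathbb N$. Then (5.6) solves (1.1) for the diagonal form with coefficients $\lambda^2c_i/n_i^2$. These coefficient vectors are dense in $(0,\infty)^r$ as $\lambda$ and the $n_i$ vary. The same argument now applies in dimension $r$, and in higher dimensions by ignoring the extra variables. $\square$
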